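\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}

\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{rmk}[lma]{Remark}
\newtheorem{qst}[lma]{Question}

\newcounter{theoremintro}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{thmIntro}[theoremintro]{Theorem}
\newtheorem{exaIntro}[theoremintro]{Example}

\DeclareMathOperator{\hr}{hr}
\DeclareMathOperator{\Gen}{Gen}
\DeclareMathOperator{\sgn}{sgn}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vg}{\mathbf{g}}

\title{The holomorphic generator rank of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
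\subjclass[2020]{Primary 32E20, 46J10; Secondary 14P05, 32E30, 32V40}

\begin{document}

\begin{abstract}
We show that the Banach algebra of continuous functions on a compact manifold of dimension $m$ is generated by $m+1$ smooth functions, and that the manifold has a smooth, polynomially convex embedding into $\CC^{m+1}$.
This is optimal for every closed manifold and improves the bound $\lfloor 5m/4\rfloor$.
For closed manifolds, the generators can be chosen real-analytic, with real algebraic image.
The approximation holds in $W^{1,p}$ for every $p<\infty$, although it fails in general in $C^1$.

Following Thiel's approach to generators of $C^*$-algebras, we determine when generating tuples are dense.
We reduce the problem to real algebraic sets, where we show that almost every polynomial tuple generates.
\end{abstract}

\maketitle

\section{Introduction}

Given a compact space $X$, the generator problem for the Banach algebra $C(X)$ asks for the least $n$ such that the polynomials in some $f_1,\ldots,f_n\in C(X)$ are dense.
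Complex conjugates are not allowed.
A generating tuple embeds $X$ into $\CC^n$, and the image $Y$ is \emph{polynomially convex}:
for every $w\in\CC^n\setminus Y$ there is a polynomial $q$ with $|q(w)|>\sup_Y|q|$.
We refer to \cite{Sto07} for background.

A closed manifold of dimension $m$ needs at least $m+1$ generators, for cohomological reasons \cite{Bro61,DucSto81}.
Vodovoz and Zaidenberg \cite{VodZai71} showed that $m+1$ \emph{continuous} generators suffice.
The smooth problem is more rigid:
\emph{What is the least $n$ such that every compact $m$-manifold has a smooth, polynomially convex embedding into $\CC^n$, and how many smooth generators are needed?}
This is the subject of a series of papers by Gupta and Shafikov \cite{GupSha20,GupSha21,GupSha25};
see also the related questions of Izzo and Stout \cite{IzzSto18}.

The classical approach uses totally real embeddings, that is, embeddings without complex tangents.
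The perturbation theorems of Forstneri\v{c} and Rosay \cite{ForRos93}, Forstneri\v{c} \cite{For94}, and L{\o}w and Wold \cite{LowWol09} lead to the bound $\lfloor 3m/2\rfloor$ for $m\geq 2$.
One cannot do better in this way, as shown by Ho, Jacobowitz and Landweber \cite{HoJacLan12}:

\begin{exaIntro}
\label{exa:CP2}
Let $M=(\CC P^2)^k$, which has dimension $m=4k$, and let $\vf\colon M\to\CC^n$ be a totally real immersion.
Then $TM\otimes\CC$ is a subbundle of the trivial bundle of rank $n$.
With $x_1,\ldots,x_k$ the standard generators of the cohomology ring, the quotient bundle has total Chern class
\[
\prod_{j=1}^k(1-x_j^2)^{-3}=\prod_{j=1}^k(1+3x_j^2).
\]
Its $2k$-th Chern class is therefore nonzero, and so $n\geq 6k=3m/2$.
If the polynomials in a smooth tuple $\vf$ are dense in $C^1(M)$, then $\vf$ is a totally real immersion.
Thus, $C^1(M)$ is not generated by fewer than $3m/2$ smooth functions.
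\end{exaIntro}

Below $\lfloor 3m/2\rfloor$, one has to deal with complex tangents.
By analysing their degeneracies and perturbing one stratum at a time, Gupta and Shafikov \cite{GupSha25} reached $\lfloor 5m/4\rfloor$ for $m\geq 4$;
see also \cite{AroSamWol25} for perturbations relative to a polynomially convex set.
This is the best bound known to us.
It exceeds $m+1$ for every $m\geq 8$.

We take a different route, through real algebraic sets.
To pass to generic smooth tuples and to arbitrary manifolds, we adapt Thiel's generator rank for $C^*$-algebras \cite{Thi21}.
His idea is to study the \emph{density} of generating tuples in place of their existence.
Density can be tested on one target element at a time and up to an error, so that it suffices to treat a class of model algebras.
Baire's theorem then produces exact generators.
We apply this without the involution and obtain the \emph{holomorphic generator rank};
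see Definition~\ref{dfn:hr}.
For manifolds, it agrees with the dimension:

\begin{thmIntro}[\ref{prp:rank}, \ref{prp:embDim}]
\label{thmB}
Let $M$ be a compact manifold of dimension $m$, and let $n>m$.
Then a generic smooth map $\vf\colon M\to\CC^n$ is an embedding with polynomially convex image, and the polynomials in $\vf$ are dense in $C(M)$ and in $W^{1,p}(M)$ for every $p<\infty$.

If $M$ is closed, then $m+1$ is both the minimal number of smooth generators of $C(M)$ and the minimal dimension for a smooth, polynomially convex embedding.
\end{thmIntro}

In particular, every smooth function is approximated by polynomials in $\vf$ in every H\"older norm of exponent less than one.
By Example~\ref{exa:CP2}, this does not extend to the $C^1$-norm.
For noncompact manifolds, see Corollary~\ref{prp:proper}.

Our models are real algebraic sets, for which we prove a more precise result:

\begin{thmIntro}[\ref{prp:generic}]
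\label{thmC}
Let $Z\subseteq\RR^N$ be a real algebraic set of dimension $m$, and let $n,d>m$.
Then every $n$-tuple of complex polynomials of degree at most $d$, outside a proper real algebraic set of such tuples, generates $C(K)$ for every compact $K\subseteq Z$.
\end{thmIntro}

This also solves the problem in the analytic and in the algebraic category:

\begin{thmIntro}[\ref{prp:models}]
\label{thmD}
Let $M$ be a closed, real-analytic manifold of dimension $m$.
Then $C(M)$ is generated by $m+1$ real-analytic functions that embed $M$ as a nonsingular, polynomially convex, real algebraic subset of $\CC^{m+1}$.
\end{thmIntro}

The proof of Theorem~\ref{thmC} does not consider complex tangents at all.
If a polynomial map $\vf$ is finite and generically injective on the complexification of $Z$, then the algebra generated by $\vf$ contains a nonzero ideal, the conductor.
An annihilating measure must then live on a smaller algebraic set.
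This descent can only get stuck on a set that contains arbitrarily long walks whose steps lie alternately in the fibres of $\vf$ and of its conjugate.
A dimension count excludes such walks as soon as $n>m$.

Pushing annihilating measures down to smaller real varieties is a familiar technique;
see \cite{AndIzzWer04,Sto06}, where a convexity property is assumed.
Here, convexity is part of the conclusion.
Our walks are analogues of the lightning bolts and arrays used for sums of function algebras \cite{MarOFa83,Ste85}, and of the orbits of the two involutions of Moser and Webster \cite{MosWeb83}.

\subsection*{Notation}

Manifolds are smooth, nonempty, second countable, of pure dimension, and may have a boundary.
A closed manifold is compact and has no boundary.
Functions are complex-valued, and polynomials are holomorphic with complex coefficients.
Tuples are written in bold, and we identify a tuple $\vf=(f_1,\ldots,f_n)$ of functions with a map to $\CC^n$.
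We let $\CC[\vf]$ denote the algebra of polynomials in $f_1,\ldots,f_n$, including the constants.
A property is \emph{generic} if it holds on a dense $G_\delta$-set.

\section{The holomorphic generator rank}
\label{sec:hr}

In this short section, we adapt the definition of the generator rank and its characterization by generic tuples from \cite[Sections~2 and~3]{Thi21}.
Besides omitting the involution, we allow the generators to be perturbed in a finer topology than the one in which they are required to generate.

\begin{pgr}
\label{pgr:setting}
Let $\cE$ be a separable, unital, commutative Fr\'echet algebra, and let $\cS$ be a countable family of continuous seminorms on $\cE$.
We let $\Gen_n(\cE,\cS)$ denote the set of $\vf\in\cE^n$ such that $\CC[\vf]$ is dense in $\cE$ with respect to each $s\in\cS$.

If $X$ is a compact, metric space, we use $\cE=C(X)$ with the supremum norm, and we omit $\cS$ from the notation.

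If $M$ is a manifold, we use $\cE=C^\infty(M)$, with the topology of locally uniform convergence of all derivatives.
Fix a Riemannian metric and compact sets $K_1\subseteq K_2\subseteq\ldots$ whose interiors cover $M$.
For $K\subseteq M$ compact and $1\leq p<\infty$, set
\[
\|c\|_K:=\sup_K|c|, \quad\text{ and }\quad
\|c\|_{K,p}:=\|c\|_K+\Big(\int_K|dc|^p\Big)^{1/p}.
\]
Let $\cS_0$ consist of the seminorms $\|\cdot\|_{K_j}$, and let $\cS_1$ consist of the seminorms $\|\cdot\|_{K_j,p}$ for integers $j,p\geq 1$.
A tuple generates with respect to $\cS_0$ if and only if it generates $C(K)$ for every compact $K\subseteq M$.
Generation with respect to $\cS_1$ is stronger.
For compact $M$, it implies that $\CC[\vf]$ is dense in $W^{1,p}(M)$ for all $p<\infty$.
\end{pgr}

\begin{dfn}
\label{dfn:hr}
For $c\in\cE$, $s\in\cS$ and $\varepsilon>0$, set
\[
O_n(c,s,\varepsilon):=\big\{ \vf\in\cE^n : s(c-q(\vf))<\varepsilon \text{ for some polynomial } q \big\}.
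\]
The \emph{holomorphic generator rank} $\hr(\cE,\cS)$ is the least $r\geq 0$ for which all sets $O_{r+1}(c,s,\varepsilon)$ are dense in $\cE^{r+1}$, and it is $\infty$ if there is no such $r$.
\end{dfn}

\begin{prp}
\label{prp:Baire}
The sets $O_n(c,s,\varepsilon)$ are open, and $\Gen_n(\cE,\cS)$ is an intersection of countably many of them.
We have $\hr(\cE,\cS)<n$ if and only if $\Gen_n(\cE,\cS)$ is a dense $G_\delta$-subset of $\cE^n$.
\end{prp}
\begin{proof}
For each polynomial $q$, the function $\vf\mapsto s(c-q(\vf))$ is continuous, which shows that $O_n(c,s,\varepsilon)$ is open.
If $(c_j)_j$ is a dense sequence in $\cE$, then
\[
\Gen_n(\cE,\cS)=\bigcap_{j,k\geq 1}\ \bigcap_{s\in\cS}O_n(c_j,s,1/k).
\]
Assume that $r:=\hr(\cE,\cS)<n$.
Since $O_n(c,s,\varepsilon)$ contains $O_{r+1}(c,s,\varepsilon)\times\cE^{n-r-1}$, it is dense, and Baire's theorem applies.
The converse holds since every $O_n(c,s,\varepsilon)$ contains $\Gen_n(\cE,\cS)$.
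\end{proof}

\section{A criterion for generation}
\label{sec:criterion}

In this section, we give a purely algebraic condition under which a tuple of polynomials generates the continuous functions on a compact subset of $\RR^N$;
see Theorem~\ref{prp:criterion}.
The proof only uses the ideal structure of $C(K)$, and we isolate the relevant property in order to include Sobolev algebras.

\begin{dfn}
\label{dfn:admissible}
Let $K\subseteq\RR^N$ be compact.
A Banach algebra $B$ of continuous functions on $K$ is \emph{admissible} if:
\begin{enumerate}
\item
the restrictions of the polynomials form a dense subalgebra of $B$;
\item
every closed ideal $I\subseteq B$ contains each polynomial that vanishes on the set $\{x\in K: h(x)=0\text{ for all }h\in I\}$.
\end{enumerate}
\end{dfn}

\begin{lma}
\label{prp:admissible}
The algebra $C(K)$ is admissible for every compact $K\subseteq\RR^N$.
If $K$ is a closed submanifold of dimension $m$, and if $\max\{1,m\}<p<\infty$, then $W^{1,p}(K)$ is admissible.
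\end{lma}
\begin{proof}
For $C(K)$, this follows from the Weierstrass theorem and the description of closed ideals.

By the Sobolev embedding theorem, $W^{1,p}(K)$ is a Banach algebra of continuous functions (for an equivalent norm).
Condition~(1) holds since smooth functions are dense and can be approximated by polynomials in the $C^1$-norm.
To verify~(2), let $I$ be a closed ideal with zero set $S$, and let $h$ be a polynomial that vanishes on $S$.
Treating real and imaginary parts separately, we may assume that $h$ is real on $\RR^N$.
For $\varepsilon>0$, set
\[
h_\varepsilon:=\sgn(h)\,(|h|-\varepsilon)_+.
\]
Then $|h-h_\varepsilon|\leq\varepsilon$, and $d(h-h_\varepsilon)=1_{\{|h|<\varepsilon\}}\,dh$ almost everywhere on $K$.
Since $dh=0$ almost everywhere on $\{h=0\}$, dominated convergence shows that $h_\varepsilon\to h$ in $W^{1,p}(K)$.
Thus, it suffices to prove that $h_\varepsilon\in I$.

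The function $h_\varepsilon$ vanishes outside the compact set $C:=\{x\in K:|h(x)|\geq\varepsilon\}$, which we may assume to be nonempty.
Since $C\cap S=\emptyset$, there are $h_1,\ldots,h_k\in I$ such that $b:=\sum_j\bar h_jh_j\in I$ is strictly positive on $C$.
Choose a smooth function $\varphi$ on $\RR$ with $\varphi(t)=1/t$ for $t\geq\min_Cb$.
Then $\varphi\circ b\in W^{1,p}(K)$, and $h_\varepsilon=h_\varepsilon\,(\varphi\circ b)\,b\in I$.
\end{proof}

\begin{pgr}
\label{pgr:finite}
By an \emph{algebraic set} we mean a Zariski closed, possibly reducible, subset $W\subseteq\CC^N$.
We let $\CC[W]$ denote its algebra of polynomial functions, and we set $\dim(\emptyset):=-1$.
A polynomial map $\vf\colon\CC^N\to\CC^n$ is \emph{finite on $W$} if $\CC[W]$ is a finitely generated module over the subalgebra $\CC[\vf]|_W$.

We use the following standard facts;
see \cite[Chapters~1 and~2]{Sha13}.
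If $\vf$ is finite on $W$, then it is finite on every algebraic subset $E\subseteq W$, and $\vf(E)$ is an algebraic set of the same dimension as $E$.
Consequently, $W\cap\vf^{-1}(\vf(E))$ also has the same dimension as $E$.
If $W$ is irreducible, then the fibres of $W\to\vf(W)$ over a nonempty, Zariski open set have exactly $[\CC(W):\CC(\vf(W))]$ points.
\end{pgr}

The next result is a form of the classical fact that a finite, birational map has a nonzero conductor.

\begin{lma}
\label{prp:conductor}
Let $W$ be a nonempty algebraic set, and let $\vf$ be finite on $W$.
Set $R:=\CC[W]$ and $A:=\CC[\vf]|_W$.
Then at least one of the following holds:
\begin{enumerate}
\item
There exists a nonzero $h\in R$ with $hR\subseteq A$.
\item
There exists an algebraic set $E\subseteq W$ with $\dim(E)<\dim(W)$ such that for every $z\in W\setminus E$ there is $z'\in W$ with $z'\neq z$ and $\vf(z')=\vf(z)$.
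\end{enumerate}
\end{lma}
\begin{proof}
Set $e:=\dim(W)$ and $Y:=\vf(W)$.
Then $A\cong\CC[Y]$.
Let $Y_1,\ldots,Y_t$ be the irreducible components of $Y$ of dimension $e$.
For each $i$, set
\[
\delta_i:=\sum_{W'}\,[\CC(W'):\CC(Y_i)]\geq 1,
\]
where $W'$ ranges over the irreducible components of $W$ with $\vf(W')=Y_i$.
The images of the other components of $W$, and of the intersections of distinct components, meet $Y_i$ in proper algebraic subsets.
Hence, there is a proper algebraic subset $Y_i'\subseteq Y_i$ such that every point of $Y_i\setminus Y_i'$ has exactly $\delta_i$ preimages in $W$.

\emph{Case~1: We have $\delta_i\geq 2$ for all $i$.}
Let $Y'$ be the union of the sets $Y_i'$ and of the components of $Y$ of dimension less than $e$.
Then $E:=W\cap\vf^{-1}(Y')$ verifies~(2).

\emph{Case~2: We have $\delta_i=1$ for some $i$.}
Let $\mathfrak{p}\subseteq A$ be the ideal of $Y_i$.
Since $A$ is reduced and $\mathfrak{p}$ is a minimal prime, the localization $A_{\mathfrak{p}}$ is the field $\CC(Y_i)$.
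The localization $R_{\mathfrak{p}}$ is a reduced, finite-dimensional algebra over this field.
It is therefore the product of the residue fields of the primes of $R$ lying over $\mathfrak{p}$.
These primes correspond to the irreducible algebraic subsets of $W$ that map onto $Y_i$, which have dimension $e$ and hence are components of $W$.
Thus, $R_{\mathfrak{p}}$ has dimension $\delta_i=1$ over $A_{\mathfrak{p}}$, which means that $(R/A)_{\mathfrak{p}}=0$.
Since $R/A$ is a finitely generated $A$-module, it is annihilated by some $h\in A\setminus\mathfrak{p}$.
This verifies~(1).
\end{proof}

\begin{dfn}
\label{dfn:walk}
Let $V\subseteq\CC^N$ be an algebraic set, and let $\vf,\vg\colon\CC^N\to\CC^n$ be polynomial maps.
An \emph{$(\vf,\vg)$-walk of length $L$} in $V$ is a sequence $z_0,\ldots,z_L\in V$ such that, for $j=1,\ldots,L$, we have $z_{j-1}\neq z_j$ and
\[
\vf(z_{j-1})=\vf(z_j)\ \text{ if $j$ is odd}, \qquad
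\vg(z_{j-1})=\vg(z_j)\ \text{ if $j$ is even}.
\]
We let $\vf^\dagger$ denote the polynomial map obtained by conjugating the coefficients of $\vf$, so that $\vf^\dagger(z)=\overline{\vf(\bar z)}$.
\end{dfn}

\begin{thm}
\label{prp:criterion}
Let $V\subseteq\CC^N$ be an algebraic set that is invariant under complex conjugation, and let $\vf$ be a polynomial map that is finite on $V$.
Assume that, for some $L\geq 1$, there is no $(\vf,\vf^\dagger)$-walk of length $L$ in $V$.
Then $\CC[\vf]$ is dense in every admissible algebra on every compact set $K\subseteq V\cap\RR^N$.
\end{thm}
\begin{proof}
Let $B$ be admissible on $K$, and assume that $\CC[\vf]$ is not dense in $B$.
Choose a nonzero, bounded functional $u$ on $B$ that vanishes on $\CC[\vf]$, and set
\[
I:=\big\{ h\in B : u(hc)=0 \text{ for all } c\in B \big\}.
\]
This is a closed ideal with $1\notin I$.
By admissibility, its zero set $S\subseteq K$ is nonempty.
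Let $W\subseteq V$ be the Zariski closure of $S$ in $\CC^N$.
Since $S$ consists of real points, $W$ is invariant under conjugation.
Therefore, both $\vf$ and $\vf^\dagger$ are finite on $W$.

\emph{Step~1: Alternative~(1) of Lemma~\ref{prp:conductor} fails for $W$.}
Let $h$ be a polynomial with $h\,\CC[W]\subseteq\CC[\vf]|_W$.
Given a polynomial $c$, there is a polynomial $q$ such that $hc-q(\vf)$ vanishes on $W$.
By admissibility, $hc-q(\vf)$ belongs to $I$, and so
\[
u(hc)=u(q(\vf))=0.
\]
Since the polynomials are dense in $B$, we get $h\in I$.
Thus, $h$ vanishes on $S$, and hence on $W$.

\emph{Step~2: We construct a walk of length $L$.}
Call $z'\in W$ an \emph{$\vf$-partner} of $z\in W$ if $z'\neq z$ and $\vf(z')=\vf(z)$, and similarly for $\vf^\dagger$.
By Step~1, there is an algebraic set $E\subseteq W$ of smaller dimension such that every point of $W\setminus E$ has an $\vf$-partner.
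Let $E^\dagger$ be the image of $E$ under conjugation.
If $z'$ is an $\vf$-partner of $\bar z$, then $\overline{z'}$ is an $\vf^\dagger$-partner of $z$.
Hence, every point of $W$ outside $E_0:=E\cup E^\dagger$ has partners of both kinds.
Inductively, set
\[
E_{k+1}:=\big\{ z\in W : \vf(z)\in\vf(E_k) \text{ or } \vf^\dagger(z)\in\vf^\dagger(E_k) \big\}.
\]
By Paragraph~\ref{pgr:finite}, this is an increasing sequence of algebraic sets of dimension less than $\dim(W)$.
A point of $W\setminus E_{k+1}$ has partners of both kinds, and all of them lie in $W\setminus E_k$.

Choose $z_0\in W\setminus E_L$.
Passing alternately to $\vf$-partners and to $\vf^\dagger$-partners, we obtain $z_j\in W\setminus E_{L-j}$ for $j=1,\ldots,L$.
This is a walk of length $L$ in $V$, which is the desired contradiction.
\end{proof}

\begin{rmk}
Neither assumption in Theorem~\ref{prp:criterion} can be dropped.
Let $V=\{x^2+y^2=1\}\subseteq\CC^2$, which we identify with $\CC\setminus\{0\}$ using $w=x+iy$, and let $K$ be the unit circle.
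The function $w$ is injective on $V$, so there are no walks, but it is not finite on $V$.
The function $w+\frac{1}{2w}$ is finite on $V$ and maps $K$ bijectively onto an ellipse, but there are infinite walks $w,\frac{1}{2w},4w,\frac{1}{8w},\ldots$.
By the maximum principle, neither function generates $C(K)$.
\end{rmk}

\section{Generators for real algebraic sets}
\label{sec:generic}

In this section, we show that almost every polynomial map satisfies the assumptions of Theorem~\ref{prp:criterion}.
We first treat $\vf$ and $\vf^\dagger$ as independent variables.
We let $\cP_d$ denote the vector space of polynomials on $\CC^N$ of degree at most $d$.

The first lemma is a standard version of Noether normalization.

\begin{lma}
\label{prp:genFinite}
Let $V\subseteq\CC^N$ be an algebraic set of dimension $m$, let $n>m$, and let $d\geq 1$.
Then every $\vf\in\cP_d^n$ outside a proper algebraic subset is finite on $V$.
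\end{lma}
\begin{proof}
Let $V'$ be the closure of $V$ in projective space, and let $V_\infty:=V'\setminus V$, which has dimension at most $m-1$.
For each $\xi\in V_\infty$, the tuples $\vf$ whose homogeneous part of degree $d$ vanishes at $\xi$ form a linear subspace of codimension $n$.
The union of these subspaces is therefore contained in a proper algebraic subset of $\cP_d^n$.

For $\vf$ outside this subset, homogenization in degree $d$ extends $\vf|_V$ to a morphism $V'\to\CC P^n$ under which the preimage of $\CC^n$ is $V$.
Hence, $\vf|_V\colon V\to\CC^n$ is a proper morphism of affine varieties, and thus finite.
\end{proof}

\begin{lma}
\label{prp:genWalk}
Let $V\subseteq\CC^N$ be an algebraic set of dimension $m$, and let $n,d>m$.
Then the pairs $(\vf,\vg)$ for which there is an $(\vf,\vg)$-walk of length $m+1$ in $V$ lie in a proper algebraic subset of $\cP_d^n\times\cP_d^n$.
\end{lma}
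\begin{proof}
By a \emph{pattern} we mean a finite graph, possibly with parallel edges, whose edges are coloured red and blue so that the edges of each colour form a forest.
A pair $(\vf,\vg)$ \emph{realizes} a pattern if the vertices can be placed at pairwise distinct points of $V$ such that $\vf$ agrees at the two ends of every red edge, and $\vg$ agrees at the two ends of every blue edge.

\emph{Claim: Given a pattern with $v\leq d+1$ vertices and $a$ edges such that $na>mv$, the pairs that realize it lie in a proper algebraic subset.}

To prove the claim, fix distinct points $z_1,\ldots,z_v\in V$.
The evaluation map $\cP_d\to\CC^v$ is surjective, since for each $i$ there is a product of $v-1$ affine functions that vanishes at $z_j$ exactly for $j\neq i$.
Further, the functionals $t\mapsto t_i-t_j$ on $\CC^v$, where $\{i,j\}$ ranges over the edges of a forest, are linearly independent.
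Hence, the pairs that realize the pattern at $z_1,\ldots,z_v$ form a linear subspace of codimension $na$.
Letting the points vary, we obtain a locally closed subset of $V^v\times\cP_d^n\times\cP_d^n$ of dimension at most
\[
mv+\dim(\cP_d^n\times\cP_d^n)-na<\dim(\cP_d^n\times\cP_d^n).
\]
The Zariski closure of its projection to $\cP_d^n\times\cP_d^n$ is therefore a proper subset.
This proves the claim.

Now let $z_0,\ldots,z_{m+1}$ be an $(\vf,\vg)$-walk.
Colour the odd steps red and the even steps blue.

\emph{Case~1: The points are pairwise distinct.}
Then $(\vf,\vg)$ realizes a path with $v=m+2\leq d+1$ vertices and $a=m+1$ edges.
We have
\[
na\geq(m+1)^2>m(m+2)=mv.
\]

\emph{Case~2: Some point is repeated.}
Choose $i<j$ with $z_i=z_j$ and with $k:=j-i$ minimal.
Then $2\leq k\leq m+1$, and $z_i,\ldots,z_{j-1}$ are pairwise distinct.
The steps from $z_i$ to $z_j$ form a cycle with $v=a=k$.
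Both colours occur in this cycle, so the edges of each colour form a forest.
Thus, $(\vf,\vg)$ realizes a pattern with $na=nk>mk=mv$.

Only finitely many patterns arise, and the claim applies to each of them.
\end{proof}

The Zariski closure $V\subseteq\CC^N$ of a real algebraic set $Z\subseteq\RR^N$ is invariant under conjugation and satisfies $V\cap\RR^N=Z$.
Its complex dimension is the dimension of $Z$;
see \cite[Section~2.8]{BocCosRoy98}.

\begin{thm}
\label{prp:generic}
Let $Z\subseteq\RR^N$ be a real algebraic set of dimension $m$, with Zariski closure $V\subseteq\CC^N$, and let $n,d>m$.
Then every $\vf\in\cP_d^n$ outside a proper real algebraic subset has the following properties:
\begin{enumerate}
\item
$\vf$ is finite on $V$, and $(\vf,\vf^\dagger)$ is injective on $V$;
\item
$\CC[\vf]$ is dense in every admissible algebra on every compact set $K\subseteq Z$.
\end{enumerate}
In particular, these tuples are dense in $\cP_d^n$.
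\end{thm}
\begin{proof}
By Lemmas~\ref{prp:genFinite} and~\ref{prp:genWalk}, there is a nonzero polynomial $Q$ on $\cP_d^n\times\cP_d^n$ such that $Q(\vf,\vg)\neq 0$ implies that $\vf$ is finite on $V$ and that there is no $(\vf,\vg)$-walk of length $m+1$ in $V$.
Let $\alpha$ denote the vector of coefficients of $\vf$.
Then $Q(\vf,\vf^\dagger)=Q(\alpha,\bar\alpha)$ does not vanish identically, because the monomials in $\alpha$ and $\bar\alpha$ are linearly independent functions.
Its zero set is therefore a proper real algebraic subset of $\cP_d^n$.

Let $\vf$ satisfy $Q(\vf,\vf^\dagger)\neq 0$.
Then~(2) follows from Theorem~\ref{prp:criterion}.
If distinct points $z,z'\in V$ had the same image under $(\vf,\vf^\dagger)$, then $z,z',z,z',\ldots$ would give walks of every length.
This shows~(1).
\end{proof}

\begin{qst}
Does statement~(2) of Theorem~\ref{prp:generic} hold for almost every \emph{linear} map $\vf\colon\CC^N\to\CC^{m+1}$?
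\end{qst}

\section{Generators for manifolds}
\label{sec:manifolds}

In this section, we deduce the main results.
We first consider closed manifolds, and we then use Proposition~\ref{prp:Baire} to pass to arbitrary manifolds.

\begin{pgr}
\label{pgr:tools}
By the Nash--Tognoli theorem, every closed manifold is diffeomorphic to a nonsingular real algebraic set;
see \cite{Tog73} and \cite[Section~14.1]{BocCosRoy98}.
If the manifold is real-analytic, then the diffeomorphism can be chosen real-analytic, by the approximation theorem of Grauert and Morrey.
By Whitney's theorem, the embeddings of a compact $m$-manifold into $\CC^n$ are open and dense among the smooth maps whenever $2n\geq 2m+1$.
For both results, see \cite[Chapter~2]{Hir76}.

If $Y\subseteq\CC^n$ is compact and the polynomials are dense in $C(Y)$, then $Y$ is polynomially convex.
Indeed, if $|q(w)|\leq\sup_Y|q|$ for all polynomials $q$, then evaluation at $w$ extends to a character of $C(Y)$, and so $w\in Y$.
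\end{pgr}

\begin{thm}
\label{prp:models}
Let $M$ be a closed manifold of dimension $m$, and let $n>m$.
Then every element of $C^\infty(M)^n$ is a limit of embeddings $\vf\colon M\to\CC^n$ such that:
\begin{enumerate}
\item
$\CC[\vf]$ is dense in $C(M)$, and in $W^{1,p}(M)$ for every $p<\infty$;
\item
$\vf(M)$ is a nonsingular, polynomially convex, real algebraic subset of $\CC^n$.
\end{enumerate}
If $M$ is real-analytic, then these embeddings can be chosen real-analytic.
\end{thm}
\begin{proof}
By Paragraph~\ref{pgr:tools}, we may assume that $M=Z\subseteq\RR^N$ is a nonsingular real algebraic set.
The last statement will then hold because we choose $\vf$ to be polynomial.
Let $V$ be the Zariski closure of $Z$.

Let $U\subseteq C^\infty(Z)^n$ be open and nonempty.
After shrinking $U$, we may assume that it consists of embeddings.
Smooth functions on $Z$ extend to $\RR^N$, where they can be approximated by polynomials, locally uniformly with all derivatives.
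Hence, there is $d>m$ such that $\{\vf\in\cP_d^n:\vf|_Z\in U\}$ is nonempty.
This set is open, so it contains a tuple $\vf$ as in Theorem~\ref{prp:generic}.
By Lemma~\ref{prp:admissible}, $\CC[\vf]$ is dense in $C(Z)$ and in $W^{1,p}(Z)$ for all large $p$.
This implies~(1), and it shows that $\vf(Z)$ is polynomially convex.

To show that $\vf(Z)$ is real algebraic, consider
\[
\Phi:=\Big(\frac{\vf+\vf^\dagger}{2},\frac{\vf-\vf^\dagger}{2i}\Big)\colon\CC^N\to\CC^{2n}.
\]
This map has real coefficients, it is finite and injective on $V$, and on $Z$ it agrees with $(\operatorname{Re}\vf,\operatorname{Im}\vf)$.
Thus, $\Phi(V)$ is an algebraic set, namely the Zariski closure of $\Phi(Z)$.
If $z\in V$ and $\Phi(z)$ is real, then $\Phi(\bar z)=\Phi(z)$, and so $z=\bar z$.
It follows that $\Phi(Z)=\Phi(V)\cap\RR^{2n}$ is a real algebraic set.

Finally, let $z\in Z$.
Then $V$ is smooth at $z$, with tangent space $T_zZ\otimes\CC$, and $d\Phi$ is injective on this space because $\vf|_Z$ is an immersion.
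Further, $z$ is the only preimage of $\Phi(z)$ in $V$.
Hence, the inclusion of the local ring of $\Phi(V)$ at $\Phi(z)$ into the local ring of $V$ at $z$ is finite and surjective on cotangent spaces.
By Nakayama's lemma, it is an isomorphism.
Thus, $\Phi(Z)$ is nonsingular.
\end{proof}

\begin{thm}
\label{prp:rank}
Let $M$ be a manifold of dimension $m$.
Then
\[
\hr(C^\infty(M),\cS_0)=\hr(C^\infty(M),\cS_1)=m.
\]
In particular, if $n>m$, then a generic smooth $n$-tuple generates with respect to $\cS_1$.
\end{thm}
\begin{proof}
It is clear that $\hr(C^\infty(M),\cS_0)\leq\hr(C^\infty(M),\cS_1)$.

\emph{Step~1: We show that $\hr(C^\infty(M),\cS_1)\leq m$.}
Let $n>m$, let $\vf\in C^\infty(M)^n$, $c\in C^\infty(M)$, $s=\|\cdot\|_{K,p}\in\cS_1$ and $\varepsilon>0$.
Some open neighbourhood $\Omega\subseteq M$ of $K$ embeds into a closed $m$-manifold $M'$.
Indeed, attach an open collar to the boundary of $M$, choose a regular sublevel set of a smooth exhaustion function that contains $K$ in its interior, and let $M'$ be its double.

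Choose a smooth function $\varphi$ with compact support in $\Omega$ that equals $1$ near $K$.
Choose $\vf'\in C^\infty(M')^n$ and $c'\in C^\infty(M')$ that agree with $\vf$ and $c$ on a neighbourhood in $\Omega$ of the support of $\varphi$.
Let $\vf_1,\vf_2,\ldots$ be tuples as in Theorem~\ref{prp:models} that converge to $\vf'$, and set
\[
\vg_k:=\vf+\varphi\,(\vf_k-\vf')\in C^\infty(M)^n.
\]
Then $\vg_k\to\vf$, and $\vg_k=\vf_k$ near $K$.
For $p'>\max\{p,m\}$, the norm of $W^{1,p'}(M')$ dominates a multiple of $s$.
Since $c'$ is a limit of polynomials in $\vf_k$ for this norm, we get $\vg_k\in O_n(c,s,\varepsilon)$.
Thus, $O_n(c,s,\varepsilon)$ is dense.

\emph{Step~2: We show that $\hr(C^\infty(M),\cS_0)\geq m$.}
Let $1\leq n\leq m$, and let $D\subseteq\RR^n$ be the closed unit ball.
Choose smooth embeddings $\iota_1,\iota_2$ of $D$ into the interior of $M$ with disjoint images, and choose $\vf\in C^\infty(M)^n$ with $\vf(\iota_1(x))=x$ and $\vf(\iota_2(y))=-iy$.
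If $|\vg-\vf|<1/2$ on these images, then the map
\[
D\times D\to\CC^n,\quad (x,y)\mapsto\vg(\iota_1(x))-\vg(\iota_2(y)),
\]
differs from $(x,y)\mapsto x+iy$ by less than $1$.
By Brouwer degree, it has a zero.
Thus, $\vg$ is not injective and does not generate.
By Proposition~\ref{prp:Baire}, we get $\hr(C^\infty(M),\cS_0)\geq n$.
\end{proof}

\begin{cor}
\label{prp:embDim}
Let $M$ be a compact manifold of dimension $m$, and let $n>m$.
Then a generic smooth map $\vf\colon M\to\CC^n$ is an embedding with polynomially convex image, such that $\CC[\vf]$ is dense in $C(M)$ and in $W^{1,p}(M)$ for all $p<\infty$.

If $M$ is closed and $m\geq 1$, then $M$ has no polynomially convex embedding into $\CC^m$, and $C(M)$ is not generated by $m$ functions.
\end{cor}
\begin{proof}
The first statement follows from Theorem~\ref{prp:rank} and Paragraph~\ref{pgr:tools}.
The second is the known fact that no closed topological $m$-manifold in $\CC^m$ is polynomially convex;
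see \cite{Bro61,DucSto81} and \cite[Section~2.3]{Sto07}.
\end{proof}

\begin{cor}
\label{prp:proper}
Every $m$-manifold without boundary has a smooth, proper embedding into $\CC^{m+1}$ such that every compact subset $Y$ of the image is polynomially convex and the polynomials are dense in $C(Y)$.
\end{cor}
\begin{proof}
Equip $C^\infty(M)^{m+1}$ with the strong Whitney topology.
It is a Baire space in which the proper embeddings form a nonempty open set;
see \cite[Chapter~2]{Hir76}.
For $s\in\cS_1$, the sets $O_{m+1}(c,s,\varepsilon)$ are open in this finer topology.
They are also dense, because the perturbations $\vg_k-\vf$ in the proof of Theorem~\ref{prp:rank} are supported in a fixed compact set.
By Proposition~\ref{prp:Baire}, some proper embedding belongs to $\Gen_{m+1}(C^\infty(M),\cS_1)$.
\end{proof}

\section{Generators for compact metric spaces}
\label{sec:metric}

In this section, we compare the holomorphic generator rank of $C(X)$ with its generator rank as a $C^*$-algebra, which is $\dim(X\times X)$ by \cite[Section~5]{Thi21}.
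For polyhedra, the existence of $\dim(X)+1$ generators is due to \cite{VodZai71}, and we make no claim of priority for the upper bound below.
We include the argument since it shows how the algebraic case passes to limits.

\begin{prp}
\label{prp:metric}
Let $X$ be a nonempty, finite-dimensional, compact, metric space.
Then
\[
\Big\lfloor\frac{\dim(X\times X)}{2}\Big\rfloor\leq\hr(C(X))\leq\dim(X).
\]
\end{prp}
\begin{proof}
Set $m:=\dim(X)$, and let $\vf\in C(X)^{m+1}$, $c\in C(X)$ and $\varepsilon>0$.
Using the nerve of a sufficiently fine open cover, we obtain a compact polyhedron $P\subseteq\RR^N$ of dimension at most $m$, a continuous map $\psi\colon X\to P$, and continuous $\vf'$ and $c'$ on $P$ such that $\vf'\circ\psi$ and $c'\circ\psi$ are within $\varepsilon/2$ of $\vf$ and $c$.
The polyhedron lies in a finite union of affine subspaces of dimension at most $m$.
By the Weierstrass theorem and Theorem~\ref{prp:generic}, there is a tuple $\vg$ within $\varepsilon/2$ of $\vf'$ that generates $C(P)$.
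Then $\vg\circ\psi$ is within $\varepsilon$ of $\vf$, and $c$ is within $\varepsilon$ of a polynomial in $\vg\circ\psi$.
This proves the upper bound.

Set $r:=\hr(C(X))$.
By Proposition~\ref{prp:Baire}, the injective maps are dense in $C(X,\RR^{2r+2})$.
By \cite[Section~5]{Thi21}, this is equivalent to $\dim(X\times X)\leq 2r+1$, which gives the lower bound.
\end{proof}

The dimension of $X\times X$ is either $2\dim(X)$ or $2\dim(X)-1$;
see \cite{Dra01}.
In the first case, Proposition~\ref{prp:metric} gives $\hr(C(X))=\dim(X)$.
Then generating $n$-tuples are dense for the Banach algebra $C(X)$ exactly when they are dense for the $C^*$-algebra $C(X)$.
We do not know what happens in the second case:

\begin{qst}
Do we have $\hr(C(X))=\dim(X)$ if $\dim(X\times X)=2\dim(X)-1$?
\end{qst}

\begin{thebibliography}{ASW25}

\bibitem[AIW04]{AndIzzWer04}
J.~T. Anderson, A.~J. Izzo, and J.~Wermer, Polynomial approximation on real-analytic varieties in $\CC^n$, \emph{Proc. Amer. Math. Soc.} \textbf{132} (2004), 1495--1500.

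\bibitem[ASW25]{AroSamWol25}
L.~Arosio, H.~Samuelsson Kalm, and E.~F. Wold, Polynomial convexity of $\bar\partial$-flat perturbations of totally real sets, preprint, 2025.

\bibitem[BCR98]{BocCosRoy98}
J.~Bochnak, M.~Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, Berlin, 1998.

\bibitem[Bro61]{Bro61}
A.~Browder, Cohomology of maximal ideal spaces, \emph{Bull. Amer. Math. Soc.} \textbf{67} (1961), 515--516.

\bibitem[Dra01]{Dra01}
A.~N. Dranishnikov, Cohomological dimension theory of compact metric spaces, \emph{Topology Atlas Invited Contributions} \textbf{6} (2001).

\bibitem[DS81]{DucSto81}
T.~Duchamp and E.~L. Stout, Maximum modulus sets, \emph{Ann. Inst. Fourier (Grenoble)} \textbf{31} (1981), 37--69.

\bibitem[For94]{For94}
F.~Forstneri\v{c}, Approximation by automorphisms on smooth submanifolds of $\CC^n$, \emph{Math. Ann.} \textbf{300} (1994), 719--738.

\bibitem[FR93]{ForRos93}
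F.~Forstneri\v{c} and J.-P. Rosay, Approximation of biholomorphic mappings by automorphisms of $\CC^n$, \emph{Invent. Math.} \textbf{112} (1993), 323--349.

\bibitem[GS20]{GupSha20}
P.~Gupta and R.~Shafikov, Polynomially convex embeddings of even-dimensional compact manifolds, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} \textbf{21} (2020), 1649--1666.

\bibitem[GS21]{GupSha21}
P.~Gupta and R.~Shafikov, Polynomially convex embeddings of odd-dimensional closed manifolds, \emph{J. Reine Angew. Math.} \textbf{777} (2021), 273--299.

\bibitem[GS25]{GupSha25}
P.~Gupta and R.~Shafikov, Polynomially convex embeddings and CR singularities of real manifolds, preprint, 2025.

\bibitem[Hir76]{Hir76}
M.~W. Hirsch, \emph{Differential topology}, Graduate Texts in Mathematics \textbf{33}, Springer, New York, 1976.

\bibitem[HJL12]{HoJacLan12}
P.~T. Ho, H.~Jacobowitz, and P.~Landweber, Optimality for totally real immersions and independent mappings of manifolds into $\CC^N$, \emph{New York J. Math.} \textbf{18} (2012), 463--477.

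\bibitem[IS18]{IzzSto18}
A.~J. Izzo and E.~L. Stout, Hulls of surfaces, \emph{Indiana Univ. Math. J.} \textbf{67} (2018), 2061--2087.

\bibitem[LW09]{LowWol09}
E.~L{\o}w and E.~F. Wold, Polynomial convexity and totally real manifolds, \emph{Complex Var. Elliptic Equ.} \textbf{54} (2009), 265--281.

\bibitem[MO83]{MarOFa83}
D.~E. Marshall and A.~G. O'Farrell, Approximation by a sum of two algebras. The lightning bolt principle, \emph{J. Funct. Anal.} \textbf{52} (1983), 353--368.

\bibitem[MW83]{MosWeb83}
J.~K. Moser and S.~M. Webster, Normal forms for real surfaces in $\CC^2$ near complex tangents and hyperbolic surface transformations, \emph{Acta Math.} \textbf{150} (1983), 255--296.

\bibitem[Sha13]{Sha13}
I.~R. Shafarevich, \emph{Basic algebraic geometry 1}, third ed., Springer, Heidelberg, 2013.

\bibitem[Ste85]{Ste85}
Y.~Sternfeld, Dimension, superposition of functions and separation of points, in compact metric spaces, \emph{Israel J. Math.} \textbf{50} (1985), 13--53.

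\bibitem[Sto06]{Sto06}
E.~L. Stout, Holomorphic approximation on compact, holomorphically convex, real-analytic varieties, \emph{Proc. Amer. Math. Soc.} \textbf{134} (2006).

\bibitem[Sto07]{Sto07}
E.~L. Stout, \emph{Polynomial convexity}, Progress in Mathematics \textbf{261}, Birkh\"auser, Boston, 2007.

\bibitem[Thi21]{Thi21}
H.~Thiel, The generator rank of $C^*$-algebras, \emph{J. Funct. Anal.} \textbf{280} (2021), 108874, arXiv:1210.6608.

\bibitem[Tog73]{Tog73}
A.~Tognoli, Su una congettura di Nash, \emph{Ann. Scuola Norm. Sup. Pisa (3)} \textbf{27} (1973), 167--185.

\bibitem[VZ71]{VodZai71}
D.~E. Vodovoz and M.~G. Zaidenberg, On the number of generators in the algebra of continuous functions, \emph{Math. Notes} \textbf{10} (1971), 746--748.

\end{thebibliography}

\end{document}
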